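# Discrete Liouville first passage percolation converges to the Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ang showed that discrete and continuum Liouville first passage percolation (LFPP) agree up to a factor $n^{o(1)}$. For every $\gamma\in(0,2)$ we prove that both models, divided by the pure power $n^{2/d_\gamma+\gamma^2/(2d_\gamma)}$, converge in probability to constant multiples of the $\gamma$-Liouville quantum gravity (LQG) metric. In particular, their ratio tends to a constant. We also prove the subcritical case of Ding and Gwynne's conjecture that the LFPP normalizing constants are asymptotic to a pure power.

## 1. Introduction

Fix $\gamma\in(0,2)$, let $d_\gamma>2$ be the LQG dimension, and put
$$\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2>2 .$$
Let $g$ be a zero-boundary Gaussian free field (GFF) on $(0,1)^2$, with LQG metric $D_g$. Let $\eta^n$ be a zero-boundary discrete GFF on $\{0,\dots,n\}^2$, whose covariance is the random walk Green function. Write $[\,\cdot\,]$ for rounding to $\mathbb Z^2$. As in [A], we consider two distances.

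* $D_n(x,y;S)$ is the minimum of $\sum_j e^{\xi\sqrt{\pi/2}\,\eta^n(x_j)}$ over nearest-neighbour paths in $S$ from $x$ to $y$.
* $D_n^{\rm circ}(x,y;S)$ is the infimum of $\int e^{\xi h^n_1}|dz|$ over paths in $\overline S$ from $x$ to $y$, where $h^n_1$ is the unit circle average of $h^n=g(\cdot/n)$.

### Previous results

Ang [A] coupled the two models so that, in rectilinear polygons away from the boundary, their distances agree up to $n^{o(1)}$. He deduced that macroscopic distances are $n^{\xi Q+o(1)}$. Ding and Dunlap [DD] obtained subsequential scaling limits of the lattice model for sufficiently small $\xi$, without identifying them.

For LFPP defined with the heat-kernel mollifier, Ding, Dubédat, Dunlap and Falconet [DDDF] proved tightness, and Gwynne and Miller [GM], building on [DFGPS], proved convergence. The normalization is the median crossing distance $\mathfrak a_\varepsilon$ of the unit square. Tightness for other regularizations, such as circle averages, was left open [DFGPS, Remark 1.1].

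Ding and Gwynne [DG] proved that $\mathfrak a_\varepsilon$ equals $\varepsilon^{1-\xi Q}$ up to polylogarithmic factors. They conjectured that $\mathfrak a_\varepsilon\sim c\,\varepsilon^{1-\xi Q}$.

To our knowledge these are the strongest earlier results on the questions treated here.

### New results

**Theorem 1.** There are constants $c_{\rm lat},c_{\rm circ}\in(0,\infty)$, depending only on $\gamma$, with the following property. Couple $\eta^n$ and $g$ so that $\sqrt{\pi/2}\,\eta^n([n\,\cdot])\to g$ in probability against each test function. Ang's projection coupling is an example. Let $V$ be the interior of a simple polygon with $\overline V\subset(0,1)^2$. Then
$$n^{-\xi Q}D_n([nu],[nv];[nV])\to c_{\rm lat}\,D_g(u,v;V),$$
$$n^{-\xi Q}D^{\rm circ}_n(nu,nv;nV)\to c_{\rm circ}\,D_g(u,v;V)$$
in probability, uniformly on compact subsets of $V\times V$. In particular, the ratio of the two distances tends to $c_{\rm lat}/c_{\rm circ}$, locally uniformly off the diagonal.

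We deduce this from a whole-plane result. Let $h$ be a whole-plane GFF with circle averages $h_r(z)$ and $h_1(0)=0$, and let $D_h$ be its LQG metric. For a kernel $\rho$ of mass one, let $\rho_\varepsilon$ be its mass-one dilation by $\varepsilon$. Set
$$d^\varepsilon(u,v)=\varepsilon^{\xi Q-1}\inf_{P:u\to v}\int_P e^{\xi X^\varepsilon(z)}\,|dz|$$
in each of three *schemes*.

* **Heat.** $X^\varepsilon=h*\rho_\varepsilon$ with $\rho(x)=\pi^{-1}e^{-|x|^2}$.
* **Circle.** $X^\varepsilon=h*\rho_\varepsilon$ with $\rho$ uniform on the unit circle.
* **Lattice.** $X^\varepsilon(z)$ is the value of $h*\rho_\varepsilon$ at the point of $\varepsilon\mathbb Z^2$ nearest to $z$. The kernel $\rho$, constructed in §2.2, makes this exactly $\sqrt{\pi/2}$ times a whole-plane discrete GFF. Paths follow lattice edges, and endpoints are rounded to the lattice.

**Theorem 2.** In each scheme there is $c\in(0,\infty)$ such that $d^\varepsilon\to cD_h$ in probability, locally uniformly on $\mathbb C\times\mathbb C$.

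Comparing the heat scheme with the convergence theorem of [GM], stated as (K3) below, gives the conjectured asymptotics.

**Corollary 3.** $\mathfrak a_\varepsilon=(c_{\rm heat}+o(1))\,\varepsilon^{1-\xi Q}$ as $\varepsilon\to0$.

Ang's $n^{o(1)}$ comparison also covers critical and supercritical $\xi$, and microscopic distances. We make no claim in those regimes.

### Method

The main new estimate, Proposition 6, bounds the sum of any local observable along a geodesic, with no logarithmic loss. It gives tightness at the exact power, and it is used again to show that all subsequential limits have the same constant.

Independence across annuli and the use of bump functions to attract geodesics come from [GM, GM2]. Comparing two metrics by following a geodesic of one of them is as in [DG]. The environment along infinite LQG geodesics was studied in [BBG].

## 2. Preliminaries

### 2.1 Notation and quoted results

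We write $B_r(z)$ for discs, $A_{r,s}(z)$ for annuli, and $d(u,v;U)$ for the distance along paths in $U$. The metric $e^{\xi f}\cdot d$ is obtained by weighting $d$-length by $e^{\xi f}$. Put
$$(f,f')_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla f',\qquad w_r(z)=r^{\xi Q}e^{\xi h_r(z)} .$$
Let $\mathcal F(U)$ be generated by $h|_U$ modulo additive constants. By scale invariance of $h$,
$$\frac{(D_h,d^\varepsilon)(r\,\cdot,r\,\cdot)}{w_r(0)}\ \overset{d}{=}\ (D_h,d^{\varepsilon/r}).\tag{1}$$

Besides standard facts on Gaussian fields and random walk, we use the following five results.

**(K1)** [GM, Theorem 1.2]. $D_h$ is a length metric inducing the Euclidean topology. For open $U$, $D_h(\cdot,\cdot;U)$ is determined by $h|_U$ (locality). Almost surely $D_{h+f}=e^{\xi f}\cdot D_h$ for all continuous $f$ (Weyl scaling). For fixed $r,z$, almost surely $D_h(r\cdot+z,r\cdot+z)=D_{h(r\cdot+z)+Q\log r}$.

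**(K2)** [DFGPS, Theorems 1.8 and 1.9]. Let $U$ be a domain, and let $K,K'\subset U$ be disjoint compact connected sets that are not points. Then $D_h(K,K';U)$ has finite moments of all real orders, and $\sup_{u,v\in K}D_h(u,v;U)$ has finite moments of all orders below $4d_\gamma/\gamma^2$. Note that $2<2/\xi<4d_\gamma/\gamma^2$.

**(K3)** [GM, Theorem 1.1], [DG, Theorem 1.11]. Put $b_\varepsilon=\varepsilon^{\xi Q-1}\mathfrak a_\varepsilon$. In the heat scheme, $d^\varepsilon/b_\varepsilon\to D_h$ locally uniformly in probability, and $|\log b_\varepsilon|=O(\log\log\varepsilon^{-1})$.

**(K4)** [GM2, Lemma 3.1], in the form of [DG, Lemma 2.1]. For each $A>0$ there are $p_A<1$ and $C_A$ such that the following holds. If $r_k=100^kr_0$ and the events $G_k\in\mathcal F(A_{r_k/2,20r_k}(z))$, $0\le k<m$, each have probability at least $p_A$, then none of them occurs with probability at most $C_A100^{-Am}$.

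**(K5)** [GM, §1.4, uniqueness of weak LQG metrics]. Let $\widetilde D$ be a measurable map from distributions to metrics on $\mathbb C$ inducing the Euclidean topology. Suppose that:

* for every whole-plane GFF plus a random continuous function, it gives a length metric satisfying locality, Weyl scaling and covariance under each fixed translation;
* the laws of $\widetilde D_h(r\cdot,r\cdot)/w_r(0)$, $r>0$, lie in a compact set of laws on metrics inducing the Euclidean topology.

Then $\widetilde D_h=cD_h$ almost surely, for a deterministic $c>0$.

### 2.2 Kernels

If $\nu$ has mass zero, then $\operatorname{Var}(h,\nu)=\frac1{2\pi}\int|\hat\nu(k)|^2|k|^{-2}dk$. For $\sqrt{\pi/2}$ times the whole-plane discrete GFF, the corresponding variance is $\frac1{2\pi}\int_{[-\pi,\pi]^2}|\hat\nu|^2/\lambda$, where $\lambda(k)=4-2\cos k_1-2\cos k_2$.

Choose a smooth even $\vartheta\ge0$, supported in $(-3\pi/2,3\pi/2)^2$, with $\sum_{m\in\mathbb Z^2}\vartheta(k+2\pi m)^2=1$. Define the lattice kernel by
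$$\hat\rho(k)=\vartheta(k)\,|k|/\sqrt{\lambda(k)} .$$
Periodizing shows that $(h*\rho)|_{\mathbb Z^2}$ has the required law modulo constants.

The function $\hat\rho-\vartheta$ has compact support, and its derivatives of order $j$ are $O(|k|^{2-j})$. A dyadic decomposition in $k$ therefore shows that $\rho$ and each of its derivatives are $O((1+|x|)^{-4})$.

**Lemma 4.** In each scheme, for $R\ge2$ there is a smooth kernel $\rho^R$ of mass one, supported in $B_R(0)$, with $\|\rho^R\|_{L^1}\le C$ and the following property. If $X^{\varepsilon,R}$ is defined with $\rho^R$ in place of $\rho$, then
$$\mathbb P\Big(\sup_{B_\varepsilon(z)}|X^\varepsilon-X^{\varepsilon,R}|>t\Big)\le Ce^{-ct^2R^2}.$$

*Proof.* By scaling take $\varepsilon=1$. In the circle scheme, mollify $\rho$ at radius $R^{-4}$. The local $\frac14$-Hölder seminorm of $h_1(\cdot)$ has Gaussian tails, which gives the bound.

In the other schemes, cut $\rho$ off smoothly at radius $R$, and restore its mass with a multiple of a fixed bump. Then $R(\rho-\rho^R)$ has mass zero, and it and its first two derivatives are $O((1+|x|)^{-3})$ uniformly in $R$. Its convolution with $h$ is thus a stationary Gaussian field whose derivatives up to order two have bounded variance. Apply Sobolev embedding and Gaussian concentration. ∎

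Write $\widehat X^\varepsilon=X^{\varepsilon,\varepsilon^{-1/2}}$, and let $\widehat d^\varepsilon$ be the corresponding metric. By a union bound, $X^\varepsilon-\widehat X^\varepsilon\to0$ locally uniformly in probability.

### 2.3 Localization

**Lemma 5.** Let $d_n$ be deterministic weighted path metrics, on $\mathbb C$ or on grids of vanishing mesh. Suppose they converge locally uniformly to a length metric $d$ inducing the Euclidean topology. Let $V$ be a bounded domain and $V'\supset\overline V$ an open set. Suppose $f_n\to f$ locally uniformly on $V'$, with $f$ continuous. Then, uniformly for $u,v$ in compact subsets of $V$,
$$(e^{\xi f}\cdot d)(u,v;V')-o(1)\le(e^{\xi f_n}\cdot d_n)(u,v;V)\le(e^{\xi f}\cdot d)(u,v;V)+o(1).$$

*Proof.* Given a small $t>0$, choose $s\in(0,t)$ with
$$\sup_{x\in\overline V,\ |x-y|\le 2s}d(x,y)<\inf_{x\in\overline V}d(x,\partial B_t(x)).$$
For such $x,y$ and large $n$, nearly minimizing paths for $d$ or $d_n$ stay in $B_t(x)$.

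For the upper bound, take a nearly optimal path for the right side and cut it at successive exits from discs of radius $s$. Replace each piece by a nearly $d_n$-minimizing path. Its unweighted length grows by at most $o(1)$. Weights change by a factor controlled by the modulus of continuity of $f$ at scale $2t$. For small $t$ the new path stays in $V$. Let $n\to\infty$ and then $t\to0$.

For the lower bound, exchange the two metrics. The number of pieces is bounded in $n$, because the total length is bounded above and each complete piece has length bounded below. The new path stays in $V'$.

Applying both arguments along convergent sequences of endpoints gives uniformity. ∎

## 3. Local observables along a geodesic

Fix $\delta\in(0,1/2)$, to be chosen in Lemma 11. Define
$$\underline X(u)=\min\{h_s(v):|v-u|\le1,\ \delta\le s\le1\},$$
and let $\underline d$ be the metric with length element $e^{\xi\underline X}|dz|$. In this section $d$ is either $D_h$ or $\underline d$. Both have the following properties.

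**(a)** The length of a path is determined by $h$ in its 3-neighbourhood. Subtracting a continuous $f\ge0$ from $h$ does not increase it. If $f\equiv M$ on that neighbourhood, the length is multiplied by $e^{-\xi M}$.

**(b)** Put $\mathsf{ac}_z=d(\partial B_1(z),\partial B_2(z))$. Then $\mathsf{ac}_z/w_1(z)$ has moments of all real orders, and its law does not depend on $z$.

**(c)** There is $C_0$ such that, with $\Lambda_r=e^{C_0\sqrt{\log r}}$, the following holds with probability tending to one as $r\to\infty$:
$$\sup_{u,v\in\partial B_{3r}}d(u,v;A_{2r,4r})\le\Lambda_rw_r,\qquad d(\partial B_{4r},\partial B_{5r})\wedge d(\partial B_{8r},\partial B_{9r})\ge\frac{w_r}{\Lambda_r}.\tag{2}$$
Here all sets, and $w_r$, are centred at a fixed point $z$.

For $D_h$, these follow from (K1) and (K2). For $\underline d$, (a) is immediate and (b) follows from Gaussian tails for local suprema.

To prove (c) for $\underline d$, note that (1), (K3) and Lemma 5 give (2) for the heat metric $d^1$, with a power of $\log r$ in place of $\Lambda_r$. A union bound over unit discs gives $\sup_{B_{10r}}|\underline X-X^1|\le C\sqrt{\log r}$ with probability tending to one. Together these give (c).

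Since $w_r/\Lambda_r\to\infty$ in probability, (c) also shows that $d$-bounded sets are almost surely bounded. Hence geodesics exist.

Fix $a\ne b$. Let $P$ be a $d$-geodesic from $a$ to $b$, chosen as a measurable function of $h$ modulo constants and parametrized by length. Put $L=d(a,b)$, and let $\mu(S)$ be the fraction of its length that $P$ spends in $S$. Set $\Delta(z)=\operatorname{dist}(z,\{a,b\})$ and
$$\mathcal Z=\{z\in\mathbb Z^2:\Delta(z)\ge2,\ P\cap\overline B_1(z)\ne\emptyset\}.$$

**Proposition 6.** There is $C$, independent of $a$ and $b$, such that for all nonnegative $\mathcal F(B_{10}(z))$-measurable variables $F_z$,
$$\mathbb E\Big[\frac1L\sum_{z\in\mathcal Z}w_1(z)F_z\Big]\le C\sup_z\|F_z\|_2 .$$

*Proof.* Fix $z$ and omit it from the notation. For $r\ge100$, the Markov property gives $h=h^0+\mathfrak h$ in $B_r$. Here $h^0$ is a zero-boundary GFF independent of $\mathcal F_{\rm out}=\mathcal F(\mathbb C\setminus B_r)$, and $\mathfrak h$ is harmonic with $\mathfrak h(z)=h_r(z)$.

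Fix a smooth $\psi:\mathbb C\to[0,1]$ equal to $1$ on $B_6(0)$ and to $0$ off $B_7(0)$. Put $\psi_r=\psi((\cdot-z)/r)$. Let $G_r$ be the event that (2) holds and
$$\sup_{B_{3r/4}}|\mathfrak h-\mathfrak h(z)|\le K,\qquad|(h,\psi_r)_\nabla|\le K.\tag{3}$$
The function $\mathfrak h$ is determined by $h$ in any neighbourhood of $\partial B_r$. So $G_r$ belongs to both $\mathcal F_{\rm out}$ and $\mathcal F(A_{r/2,20r})$. The probability of (3) is independent of $r$ and tends to one as $K\to\infty$. We always take it to be at least $1/2$.

We first prove a one-scale estimate. Suppose $20r\le\Delta(z)$, and let $H\ge0$ be a function of $(h-h_r(z))|_{B_{r/2}}$. We claim that
$$\mathbb E\Big[1_{z\in\mathcal Z}1_{G_r}H\frac{w_r}L\Big]\le C_K\,r^{C_1}\|H\|_{3/2}\;\mathbb E\mu(\overline B_{9r}),\tag{4}$$
where $C_1$ does not depend on $K$.

*Step 1: integrating out the inside.* Put
$$L_{\rm in}=d(a,\overline B_{3r})+d(b,\overline B_{3r}),\qquad L_{\rm out}=d(a,b;\mathbb C\setminus\overline B_{8r}),$$
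and let $E=G_r\cap\{L_{\rm in}\le L_{\rm out}\}$. If $z\in\mathcal Z$, then $L_{\rm in}\le L\le L_{\rm out}$. The left side of (4) is therefore at most $\mathbb E[1_EHw_r/L_{\rm in}]$. By (a), both $E$ and $w_r/L_{\rm in}$ are $\mathcal F_{\rm out}$-measurable.

Let $f_1,f_2$ be harmonic functions bounded by $K$ on $B_{3r/4}$. On $B_{r/2}$, their difference agrees with a function supported in $B_{3r/4}$ of Dirichlet norm at most $CK$. The Cameron–Martin formula and Hölder's inequality give
$$\big(\mathbb EH(h^0+f_1)\big)^{3/2}\le C_K\,\mathbb E\big[H(h^0+f_2)^{3/2}\big].$$
Average over $f_2=\mathfrak h-\mathfrak h(z)$ on the event (3). This shows that $\mathbb E[H\mid\mathcal F_{\rm out}]\le C_K\|H\|_{3/2}$ on $G_r$. So the left side of (4) is at most
$$C_K\|H\|_{3/2}\,\mathbb E[1_Ew_r/L_{\rm in}].\tag{5}$$

*Step 2: attracting the geodesic.* Write $\Lambda=\Lambda_r$. Define $M$ by $e^{\xi M}=4\Lambda^2$, and put $f=M\psi_r$.

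On $E$, take shortest paths from $a$ and from $b$ to $\overline B_{3r}$. Join their endpoints by a path in $A_{2r,4r}$ of length at most $2\Lambda w_r$. Now replace $h$ by $h-f$. No length increases. The joining path has new length at most $w_r/(2\Lambda)$. The path from $a$ crosses $A_{4r,5r}$, so it becomes shorter by at least $3w_r/(4\Lambda)$.

The new distance from $a$ to $b$ is therefore strictly less than $L_{\rm in}\le L_{\rm out}$, while $L_{\rm out}$ is unchanged. So every geodesic for $h-f$ meets $\overline B_{8r}$. It must then cross $A_{8r,9r}$, where lengths are unchanged. Consequently, on $E$,
$$\mu_{h-f}(\overline B_{9r})\ge\frac{w_r}{\Lambda L_{\rm in}} .$$
On $E$ we also have $(h,f)_\nabla\ge-MK$. By the Cameron–Martin formula,
$$\begin{aligned}\mathbb E[1_Ew_r/L_{\rm in}]&\le\Lambda e^{MK+\|f\|_\nabla^2/2}\,\mathbb E\big[\mu_{h-f}(\overline B_{9r})\,e^{(h,f)_\nabla-\|f\|_\nabla^2/2}\big]\\&=\Lambda e^{MK+M^2\|\psi\|_\nabla^2/2}\,\mathbb E\mu(\overline B_{9r}).\end{aligned}$$
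Since $M^2\le C\log r$ and $MK\le M^2+K^2$, this and (5) prove (4).

*Step 3: the first good scale.* Fix $A=12(C_1+6\xi^2+3)$. Then choose $K$ and $r_0\ge100$ so that $\mathbb P(G_r)\ge p_A$ for all $r\ge r_0$. Put $r_k=100^kr_0$, and let $N_k$ be the event that $G_{r_j}$ fails for all $j<k$. By (K4), $\mathbb P(N_k)\le Cr_k^{-A}$. We may assume $\sup_z\|F_z\|_2=1$.

Let $m$ be the least $k\geq0$ with $20r_k>\Delta(z)$. For $k<m$, apply (4) with $r=r_k$ and $H=F_z(w_1/w_{r_k})1_{N_k}$. Since $h_1(z)-h_r(z)$ has variance $\log r$, Hölder's inequality gives
$$\|H\|_{3/2}\le\|F_z\|_2\,\|w_1/w_{r_k}\|_{12}\,\mathbb P(N_k)^{1/12}\le Cr_k^{6\xi^2-A/12}.$$
On the remaining event $N_m$, use that $L\ge\mathsf{ac}_z$ when $z\in\mathcal Z$. By (b) and Hölder's inequality, its contribution is at most $C\,\mathbb P(N_m)^{1/4}\le C\Delta(z)^{-A/4}$. Thus, for $\Delta(z)\ge2$,
$$\mathbb E\Big[1_{z\in\mathcal Z}\frac{w_1(z)F_z}L\Big]\le C\sum_{k\ge0}r_k^{-3}\,\mathbb E\mu(\overline B_{9r_k}(z))+C\Delta(z)^{-A/4}.$$
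Sum over $z$, using $\sum_z\mu(\overline B_{9r}(z))\le Cr^2$ and $A/4>2$. ∎

## 4. The upper bound

In this section $d=D_h$. Let $\mathbb Q$ be the joint law of $h$ and a point $u$ sampled from $\mu$. All constants are independent of $a$ and $b$.

**Corollary 7.** There is $\theta\in(0,1)$ with the following property. Let $r>0$, and let $E_z\in\mathcal F(B_{10r}(z))$, $z\in r\mathbb Z^2$, be events of probability at most $p$. Then
$$\mathbb Q\big(E_z\text{ occurs for some $z$ with }|u-z|\le r\big)\le Cp^\theta.$$

*Proof.* By scaling take $r=1$. The boundedly many $z$ with $\Delta(z)<2$ contribute at most $Cp$. The length of $P$ inside $\overline B_1(z)$ is at most $I_z=\sup_{x,y\in\overline B_1(z)}D_h(x,y;B_2(z))$. Apply Proposition 6 to $F_z=1_{E_z}I_z/w_1(z)$. By (K2) and Hölder's inequality, $\|F_z\|_2\le Cp^\theta$. ∎

**Lemma 8.** Put $Z^{\varepsilon,R}(u)=\sup_{B_6(u)}|X^\varepsilon-X^{\varepsilon,R}|$. For $\varepsilon\le1$, $R\ge2$ and $t\ge1/R$,
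$$\mathbb Q(Z^{\varepsilon,R}(u)>t)\le CR^2\varepsilon^{-2}e^{-ct^2R^2}.$$

*Proof.* For $j\ge0$, apply Corollary 7 with $r=2^jR$ and
$$E_z=\Big\{\sup_{B_{r+6}(z)}|X^{\varepsilon,2r}-X^{\varepsilon,r}|>2^{-j/2}t/4\Big\}.$$
By Lemma 4 and a union bound, $\mathbb P(E_z)\le C4^jR^2\varepsilon^{-2}e^{-c2^jt^2R^2}$. Sum over $j$, noting that $\sum_j2^{-j/2}<4$. ∎

Define
$$S^\varepsilon(u)=\frac{\varepsilon^{\xi Q}\sup_{B_{6\varepsilon}(u)}e^{\xi X^\varepsilon}}{\inf_{v\in\overline B_\varepsilon(u)}D_h(v,\partial B_\varepsilon(v))}.$$

**Proposition 9.** For every $q\ge1$, $\mathbb E_{\mathbb Q}[S^\varepsilon(u)^q]\le C_q$. Whenever $s<t$ and $|P(s)-P(t)|\ge\varepsilon$,
$$d^\varepsilon(P(s),P(t))\le C\int_s^tS^\varepsilon(P(\tau))\,d\tau.\tag{6}$$
In particular, $\|d^\varepsilon(a,b)/D_h(a,b)\|_q\le C_q$ whenever $|a-b|\ge\varepsilon$.

*Proof.* By scaling take $\varepsilon=1$. If $|u-z|\le1$, then $S^1(u)\le S_z\,e^{\xi Z^{1,2}(u)}$, where
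$$S_z=\frac{\sup_{B_7(z)}e^{\xi X^{1,2}}}{\inf_{v\in\overline B_2(z)}D_h(v,\partial B_1(v))}.$$
This variable is $\mathcal F(B_{10}(z))$-measurable. Its denominator is at least the minimum of finitely many annulus crossing distances, so it has all moments by (K2). Corollary 7 applied to the events $\{S_z>t\}$, together with Lemma 8, gives the moment bound.

For (6), cut $P|_{[s,t]}$ at successive exits from unit discs. There is at least one complete piece. Merge the final incomplete piece with its predecessor. If a piece starts at $v$, its endpoints can be joined by an admissible path in $B_4(v)$ of bounded Euclidean length. This costs at most $C\sup_{B_4(v)}e^{\xi X^1}$. On the other hand, the integral of $S^1$ along the piece up to its exit from $B_1(v)$ is at least $\sup_{B_4(v)}e^{\xi X^1}$. This proves (6).

The last claim follows from Jensen's inequality. ∎

For compact $K$, let $\omega^\varepsilon_K(s)=\sup\{d^\varepsilon(x,y):x,y\in K,\ |x-y|\le s\}$.

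**Lemma 10.** There are $p>1$ and $\beta>0$ such that, for compact $K$, $x\in K$ and $\varepsilon\le s\le1$,
$$\mathbb E\sup_{u,v\in\overline B_s(x)}D_h(u,v;B_{2s}(x))^p\le C_Ks^{2+\beta},\qquad\mathbb E\,\omega_K^\varepsilon(s)^p\le C_Ks^\beta.\tag{7}$$

*Proof.* Let $I$ be the first supremum. The variable $I/w_{2s}(x)$ has a fixed law and is independent of $h_{2s}(x)-h_2(x)$. With $q=2/\xi$, (K2) gives
$$\mathbb E\big(e^{-\xi h_2(x)}I\big)^q=Cs^{q\xi Q-q^2\xi^2/2}=Cs^{2Q-2},$$
and $2Q-2>2$. Take $p$ slightly smaller than $q$. Hölder's inequality gives the first bound.

With Proposition 9, the same argument gives $\mathbb E\,d^\varepsilon(x,y)^p\le C_K|x-y|^{2+\beta}$ for $\varepsilon\le|x-y|\le1$. The $d^\varepsilon$-diameter of $B_{2\varepsilon}(x)$ is at most $w_\varepsilon(x)$ times a variable with bounded moments of all orders. Its $p$-th moment is thus $O(\varepsilon^{2+\beta})$. Kolmogorov chaining over the grids $2^j\varepsilon\mathbb Z^2$ gives the second bound. ∎

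## 5. The lower bound

**Lemma 11.** If $\delta$ is small enough, then in each scheme there is a field $\chi\ge\underline X$, linear in $h$, whose law modulo constants is that of $X^1+\zeta$. Here $\zeta$ is a centred Gaussian field of bounded variance, independent of $X^1$.

*Proof.* In the circle scheme take $\chi=X^1$. For the others, let $\sigma_s$ be uniform on $\partial B_s(0)$, so that $\hat\sigma_s(k)$ is the Bessel function $J_0(s|k|)$.

In the lattice scheme take $\chi(u)=h_\delta([u])$. Its spectral density on $[-\pi,\pi]^2$, normalized as in §2.2, is
$$\sum_{m\in\mathbb Z^2}\frac{J_0(\delta|k+2\pi m|)^2}{|k+2\pi m|^2}.$$
The term $m=0$ differs from $1/\lambda(k)$ by a quantity bounded uniformly in $k$ and $\delta$. The remaining sum is bounded for fixed $\delta$, and tends to infinity uniformly in $k$ as $\delta\to0$. For small $\delta$, the excess over $1/\lambda$ is therefore bounded and nonnegative. Take it as the spectral density of $\zeta$.

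In the heat scheme take $\chi=h*\int_1^2\sigma_{\delta s}*\sigma_{\delta s}\,ds$. This is an average of circle averages appearing in $\underline X$. Its Fourier multiplier is $\Phi(\delta|k|)$, where $\Phi(t)=\int_1^2J_0(st)^2ds$. The function $\Phi$ is positive, equals $1-O(t^2)$ near zero, and is of order $1/t$ at infinity. Hence $\Phi(t)\ge e^{-Ct^2}$. For small $\delta$,
$$\big(\Phi(\delta|k|)^2-e^{-|k|^2/2}\big)/|k|^2$$
is then nonnegative, bounded and $O(|k|^{-4})$. It is the spectral density of a continuous stationary field $\zeta$. ∎

**Proposition 12.** For disjoint compact sets $K_1,K_2$,
$$\lim_{t\to0}\limsup_{\varepsilon\to0}\mathbb P\big(d^\varepsilon(K_1,K_2)\le t\big)=0.$$

*Proof. Step 1: the metric $\underline d$.* Use §3 with $d=\underline d$ and $N=|a-b|\ge100$. Let $\mathsf{ar}_z$ be the infimum of the $D_h$-lengths of loops in $A_{1,3/2}(z)$ surrounding $B_1(z)$. By (K2) and gluing four rectangle crossings, $\mathsf{ar}_z/w_1(z)$ has all positive moments.

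Such loops around lattice points at distance $1$ or $\sqrt2$ must intersect, since the regions they enclose overlap and neither contains the other. Following a crossing of $A_{N/8,3N/4}(a)$ by $P$, we obtain
$$D_h(\partial B_{N/4}(a),\partial B_{N/2}(a))\le\sum_{z\in\mathcal Z}\mathsf{ar}_z .$$
The path $P$ crosses $A_{1,2}(z)$ for each $z\in\mathcal Z$, and these annuli have bounded overlap. So $\sum_{\mathcal Z}\mathsf{ac}_z\le CL$. By Hölder's inequality, (b) and Proposition 6, for $q\ge1$,
$$\mathbb E\Big(\frac1L\sum_{\mathcal Z}\mathsf{ar}_z\Big)^q\le C_q\,\mathbb E\Big[\frac1L\sum_{\mathcal Z}\mathsf{ar}_z^q\,\mathsf{ac}_z^{1-q}\Big]\le C_q' .$$
By (K2), all positive moments of $w_N(a)/\underline d(a,b)$ are therefore bounded uniformly in $a$ and $b$.

*Step 2: removing the noise.* Now let $a\in K_1$, $b\in K_2$, and let $\varepsilon$ be small. Rescale the fields of Lemma 11 to mesh $\varepsilon$, and subtract from each its average over the unit disc. These averages are centred Gaussians of bounded variance.

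Let $\ell$ and $\ell'$ be the distances from $a$ to $b$, normalized as $d^\varepsilon$, for the centred versions of $X^\varepsilon$ and $X^\varepsilon+\zeta(\cdot/\varepsilon)$. By Step 1 and $\chi\ge\underline X$, all negative moments of $\ell'$ are uniformly bounded.

Condition on $X^\varepsilon$ and use a nearly optimal path for $\ell$. Minkowski's inequality gives $\mathbb E[(\ell')^{q}\mid X^\varepsilon]\le C_q\ell^q$. Write $1/\ell=(\ell'/\ell)/\ell'$ and apply Hölder's inequality. Restoring the subtracted average, we get, uniformly in $a,b$ and small $\varepsilon$,
$$\mathbb P(d^\varepsilon(a,b)\le t)\le C_qt^q\qquad\text{for every }q .$$

*Step 3: nets.* Take nets of mesh $t^m$ in $K_1$ and $K_2$. By (7) and a union bound, the $\limsup$ in the statement is at most $Ct^{m\beta-p}+C_qt^{q-4m}$. Choose $m>p/\beta$ and $q>4m$. ∎

Since $w_R(0)\to\infty$ in probability, (1) and Proposition 12 also give, for every $T$,
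$$\lim_{R\to\infty}\limsup_{\varepsilon\to0}\mathbb P\big(d^\varepsilon(\partial B_R(0),\partial B_{2R}(0))\le T\big)=0.\tag{8}$$

## 6. Subsequential limits

By (7), the metrics $d^\varepsilon$ are tight as $\varepsilon\to0$. In the lattice scheme we interpolate them continuously, with an error that vanishes by (7). The set $\mathcal L$ of subsequential limit laws is closed and tight, hence compact.

By Proposition 12 and (8), every limit is positive off the diagonal and has bounded balls. It therefore induces the Euclidean topology and is complete. Approximate midpoints stay in compact sets and pass to the limit, so it is a length metric.

The next lemma uses the Malliavin compactness idea of [DMN]. Bounding fluctuations by the time geodesics spend in small discs is also central to [DDDF].

**Lemma 13.** Every sequence $\varepsilon\to0$ has a subsequence along which $d^\varepsilon$ converges in probability, locally uniformly.

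*Proof.* Fix $x,y\in B_R(0)$ and $T>0$, and put
$$F^\varepsilon=\min\{T,\ d^\varepsilon(x,y),\ d^\varepsilon(x,\mathbb C\setminus B_R(0))\}.$$
By (7), (8) and a diagonal argument, it suffices to show that $F^\varepsilon$ is precompact in $L^2$ along every sequence $\varepsilon\to0$.

Write $X^\varepsilon(u)=(h,e_u)_\nabla$ and $h_s(u)=(h,e^s_u)_\nabla$, with $e_u,e_u^s$ in the Cameron–Martin space. For fixed $\varepsilon$, $F^\varepsilon$ is bounded and Lipschitz in Cameron–Martin directions. So it has a Malliavin gradient, which vanishes almost surely on $\{F^\varepsilon=T\}$.

On $\{F^\varepsilon<T\}$, let $\nu$ be the $d^\varepsilon$-length measure of a minimizing path. Otherwise put $\nu=0$. On the former event $F^\varepsilon(h+tf)\le\int e^{t\xi(f,e_u)_\nabla}\nu(du)$, with equality at $t=0$. Hence
$$\nabla F^\varepsilon=\xi\int e_u\,\nu(du).$$
The measure $\nu$ has mass at most $T$ and is supported in $K=\overline B_{R+1}(0)$. Because the path is a geodesic, $\nu(B_s(u))\le\omega_K^\varepsilon(4s)$ for $s\ge\varepsilon$.

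The vectors $e_u^s-e_u^{2s}$ have squared norm $\log2$, and are orthogonal when their centres are at least $4s$ apart. Thus, for $s\ge\varepsilon$,
$$\Big\|\int(e_u^s-e_u^{2s})\,d\nu\Big\|_\nabla^2\le T\,\omega^\varepsilon_K(16s).$$
For $s'\in[\varepsilon,2\varepsilon]$, the vectors $e_u-e_u^{s'}$ have bounded norm. Their inner products are uniformly $o(1)$ when the centres are at least $\sqrt\varepsilon$ apart. Indeed, Lemma 4 reduces this to the decay of covariances between mass-zero kernels with support of diameter $O(\varepsilon)$. So
$$\Big\|\int(e_u-e_u^{s'})\,d\nu\Big\|_\nabla^2\le CT\,\omega_K^\varepsilon(4\sqrt\varepsilon)+o(1).$$
Telescoping over dyadic radii and using (7), we get for small fixed $s$
$$\limsup_{\varepsilon\to0}\ \mathbb E\Big\|\nabla F^\varepsilon-\xi\int e_u^s\,d\nu\Big\|^2_\nabla\le Cs^{\beta/p}.$$

Let $\Pi_m$ be the projection onto the first $m$ vectors of an orthonormal basis. For fixed $s$, the set $\{e_u^s:u\in K\}$ is compact. Therefore $\mathbb E\|\nabla F^\varepsilon\|_\nabla^2$ stays bounded, and
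$$\lim_{m\to\infty}\limsup_{\varepsilon\to0}\mathbb E\|(1-\Pi_m)\nabla F^\varepsilon\|_\nabla^2=0.$$
By the Gaussian Poincaré inequality, the same double limit vanishes for $\|F^\varepsilon-\mathbb E[F^\varepsilon\mid\Pi_mh]\|_2$. For fixed $m$, these conditional expectations are bounded in the Gaussian Sobolev space $W^{1,2}(\mathbb R^m)$, which embeds compactly in Gaussian $L^2$. This proves precompactness. ∎

**Proposition 14.** If $d^{\varepsilon_j}\to\widetilde D$ in probability with $\varepsilon_j\to0$, then $\widetilde D=cD_h$ for a deterministic $c\in(0,\infty)$.

*Proof.* We check the hypotheses of (K5). Pass to a subsequence along which $d^{\varepsilon_j}\to\widetilde D$ and $X^{\varepsilon_j}-\widehat X^{\varepsilon_j}\to0$ almost surely.

The truncated kernels are smooth and compactly supported, so $\widehat d^\varepsilon_\varphi$ is defined for every distribution $\varphi$. For open $U$, put
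$$\widetilde D^U_\varphi(u,v)=\inf_V\ \limsup_j\ \widehat d_\varphi^{\varepsilon_j}(u,v;V).$$
Here $V$ ranges over connected finite unions of rational discs with $u,v\in V$ and $\overline V\subset U$. This is a measurable function of $\varphi|_U$. Let $\widetilde D_\varphi=\widetilde D^{\mathbb C}_\varphi$ when this is a metric inducing the Euclidean topology, and let it be the Euclidean metric otherwise.

The truncated kernels have mass one, bounded $L^1$ norm and shrinking support. So almost surely, for all continuous $f$ simultaneously, $\widehat X^{\varepsilon_j}[h+f]-X^{\varepsilon_j}[h]\to f$ locally uniformly. Lemma 5 gives
$$\widetilde D^U_{h+f}=(e^{\xi f}\cdot\widetilde D)(\cdot,\cdot;U).$$
This yields $\widetilde D_h=\widetilde D$, the length property, locality and Weyl scaling.

For translations, put $h^z=h(\cdot+z)-h_1(z)$, and choose $z_j\in\varepsilon_j\mathbb Z^2$ tending to $z$. The pair
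$$\big(h^{z_j},\ e^{-\xi h_1(z_j)}d^{\varepsilon_j}(\cdot+z_j,\cdot+z_j)\big)$$
has the law of $(h,d^{\varepsilon_j})$. Its limit therefore has the law of $(h,\widetilde D_h)$. This means that $\widetilde D_{h^z}=e^{-\xi h_1(z)}\widetilde D_h(\cdot+z,\cdot+z)$ almost surely. Weyl scaling then gives translation covariance for every $h+f$.

Finally, by (1), the law of $\widetilde D(r\cdot,r\cdot)/w_r(0)$ belongs to $\mathcal L$ for every $r>0$. ∎

## 7. Uniqueness of the constant: proof of Theorem 2

Suppose $d^{\varepsilon_j}\to cD_h$ and $d^{\varepsilon_i'}\to c'D_h$ in probability. By §6 and symmetry, it suffices to prove $c'\le c$.

Fix $\kappa>0$ and let $\varepsilon=\varepsilon_j$. Call $z\in\mathbb Z^2$ *good* if
$$\widehat d^\varepsilon(u,v;B_4(z))\le(c+\kappa)D_h(u,v;B_3(z))\quad\text{for all }u,v\in\overline B_2(z)\text{ with }|u-v|=1.$$
Otherwise call it *bad*. For large $j$, this event belongs to $\mathcal F(B_5(z))$.

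We have $\sup_z\mathbb P(z\text{ is bad})\to0$ as $j\to\infty$. To see this, translate by a point of $\varepsilon\mathbb Z^2$ so that $|z|\le\varepsilon$, and apply Lemma 5 with $V=B_{7/2}(0)$.

Let $P$ be a $D_h$-geodesic from $0$ to a real number $N>1$. Let $\mathcal B$ be the set of points $u$ that lie within distance $2$ of a bad point or satisfy $Z^{\varepsilon,\varepsilon^{-1/2}}(u)>\kappa$. By Corollary 7 and Lemma 8, $\mathbb Q(u\in\mathcal B)\to0$ as $j\to\infty$, *uniformly in $N$*.

With $C$ as in (6), define
$$Y_N=C\int_{\mathcal B}S^\varepsilon\,d\mu .$$
By Proposition 9 and Cauchy–Schwarz, we can fix $j$ so that $\mathbb EY_N\le\kappa$ for all $N$.

Cut $P$ at successive exits from unit discs. Consider a complete piece, and let $z\in\mathbb Z^2$ be nearest to its starting point. The piece lies in $B_2(z)$. There are two cases.

* The piece contains a point outside $\mathcal B$. Then $z$ is good and $|X^\varepsilon-\widehat X^\varepsilon|\le\kappa$ on $B_4(z)$. The $d^\varepsilon$-distance between its endpoints is at most $e^{\xi\kappa}(c+\kappa)$ times its $D_h$-length.
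* The piece lies in $\mathcal B$. Then we use (6).

Summing, and adding the last incomplete piece, gives
$$\frac{d^\varepsilon(0,N)}{D_h(0,N)}\le e^{\xi\kappa}(c+\kappa)+Y_N+\frac{\operatorname{diam}_{d^\varepsilon}\overline B_1(N)}{D_h(0,N)}.$$
Take $N=\varepsilon/\varepsilon_i'$ and let $i\to\infty$. By (1), the left side has the law of $d^{\varepsilon'_i}(0,1)/D_h(0,1)$, so it tends to $c'$ in probability. The last term tends to zero in probability by (1) and (7).

Since $Y_N\ge0$ and $\mathbb EY_N\le\kappa$, we conclude that $c'\le e^{\xi\kappa}(c+\kappa)+\kappa$. Let $\kappa\to0$. ∎

## 8. The square: proof of Theorem 1

We first show that the two bounds in Lemma 5 agree for polygons.

**Lemma 15.** For $V$ as in Theorem 1, almost surely, for all $u,v\in V$,
$$\sup_{V'\supset\overline V\text{ open}}D_g(u,v;V')=D_g(u,v;V).$$

*Proof.* By local absolute continuity we may replace $g$ by $h$. By Arzelà–Ascoli and lower semicontinuity of length, the left side equals $D_h(u,v;\overline V)$.

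First let $W$ be a disc or a circular sector of angle less than $2\pi$. Its dilates $W_t$ about a suitable interior point satisfy $\overline{W_t}\subset W_{t'}$ for $t<t'$. For rational $u,v$, the function $t\mapsto D_h(u,v;W_t)$ is monotone. Hence, for all but countably many $t$,
$$D_h(\cdot,\cdot;\overline{W_t})=D_h(\cdot,\cdot;W_t)\quad\text{on }W_t\times W_t .$$
By (K1), the probability of this identity does not depend on $t$. By Fubini's theorem it equals one.

Next, by (7) and Borel–Cantelli, the internal diameters in (7) are almost surely $O(s^{\beta/(2p)})$, uniformly over dyadic $s$ and $x\in s\mathbb Z^2\cap[0,1]^2$. Chain such discs along an interior cone, with boundedly many at each scale. This joins any point of $\partial V$ to $V$ by a path in $\overline V$ of arbitrarily small length and diameter.

Finally, cover $\overline V$ by finitely many discs $B$ for which $V\cap B$ is a disc or a sector. Cut a finite-length path in $\overline V$ into finitely many pieces, each inside one such $B$. Move the cut points into $V$ by inserting arbitrarily short detours. By the first step, each piece can be replaced by a path in $V\cap B$ at arbitrarily small extra cost. ∎

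**Circle averages.** In the square write $h=g+\mathfrak h$ with $\mathfrak h$ harmonic. Then $D_g=e^{-\xi\mathfrak h}\cdot D_h$ there [GM, Remark 1.5], and $g_{1/n}=h_{1/n}-\mathfrak h$ away from the boundary. Theorem 2 and Lemmas 5 and 15 give the second convergence in Theorem 1.

**The lattice.** Let $H^n$ be the discrete harmonic extension of the values of $X^{1/n}$ on the boundary of $[0,1]^2\cap n^{-1}\mathbb Z^2$. By the discrete Markov property,
$$\phi^n=X^{1/n}-H^n$$
has the law of $\sqrt{\pi/2}\,\eta^n([n\,\cdot])$.

Seen from a compact subset of the open square, each boundary vertex has harmonic measure $O(1/n)$. Moreover,
$$|\operatorname{Cov}(X^{1/n}(x),X^{1/n}(y))|\le C+\big|\log(|x-y|\vee n^{-1})\big|.$$
So $H^n$ has locally bounded variance, uniformly in $n$. Interior estimates for discrete harmonic functions then show that $H^n$ is tight for local uniform convergence.

Take any subsequential limit in law $(h,H,c_{\rm lat}D_h)$ of $(h,H^n,d^{1/n})$, and realize the convergence almost surely by Skorokhod's theorem. The limit $g'=h-H$ of $\phi^n$ is a zero-boundary GFF, being a limit of discrete ones. By locality and Weyl scaling, $D_{g'}=e^{-\xi H}\cdot D_h$ in the square. Apply Lemma 5, with $f_n=-H^n$, to $V$ and to its small neighbourhoods. With Lemma 15, this shows that the lattice metric of $\phi^n$, restricted to $n^{-1}[nV]$, converges to $c_{\rm lat}D_{g'}(\cdot,\cdot;V)$.

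This lattice metric differs from $n^{-\xi Q}D_n$ only in giving half weight to the two endpoints. A union bound gives $\max\phi^n\le(2+o(1))\log n$ with high probability. The difference is therefore at most $n^{-\xi(Q-2)+o(1)}$, which tends to zero.

We have proved that the discrete field and its rescaled metric converge jointly in law to $(g,c_{\rm lat}D_g(\cdot,\cdot;V))$. The limiting metric is a measurable function of the limiting field. So in any coupling in which the fields converge in probability, the metrics do too [DFGPS, Lemma 1.3].

Ang's coupling is such a coupling, since the orthogonal projections onto piecewise affine functions converge strongly to the identity on $H_0^1((0,1)^2)$. ∎

## References

[A] M. Ang, *Comparison of discrete and continuum Liouville first passage percolation*, Electron. Commun. Probab. 24 (2019). arXiv:1904.09285.

[BBG] R. Basu, M. Bhatia, S. Ganguly, *Environment seen from infinite geodesics in Liouville quantum gravity*. arXiv:2107.12363.

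[DD] J. Ding, A. Dunlap, *Liouville first-passage percolation: subsequential scaling limits at high temperature*, Ann. Probab. 47 (2019). arXiv:1605.04011.

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020). arXiv:1904.08021.

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020). arXiv:1905.00380.

[DG] J. Ding, E. Gwynne, *Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity*, Sci. China Math. 66 (2023). arXiv:2108.12060.

[DMN] G. Da Prato, P. Malliavin, D. Nualart, *Compact families of Wiener functionals*, C. R. Acad. Sci. Paris 315 (1992).

[GM] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021). arXiv:1905.00383.

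[GM2] E. Gwynne, J. Miller, *Local metrics of the Gaussian free field*, Ann. Inst. Fourier 70 (2020). arXiv:1905.00379.
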